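\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\sha}{\mathalpha}{cyrletters}{"58}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\newcommand{\mub}{\boldsymbol\mu}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\phi{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{que}[thm]{Question}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Set}[thm]{Setting}
\newtheorem{Rem}[thm]{Remark}
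\newtheorem{Exa}[thm]{Example}
\newtheorem{Not}[thm]{Notation}

\begin{document}

\title[Large $p$-torsion in $\sha$ in small dimension]{Unbounded $p$-torsion in Tate-Shafarevich groups in dimension polylogarithmic in $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. The $p$-torsion of the Tate-Shafarevich group is known to be unbounded among the abelian varieties over $\QQ$ of a suitable fixed dimension. In the known constructions this dimension grows at least linearly with $p$. We show that dimension $(\log p)^c$ suffices, where $c$ is an absolute constant. For the proof we attach pencils of curves to convex lattice polygons, in such a way that their Jacobians have small dimension and a torsion point of order $p$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $A/\QQ$ be an abelian variety and let $p$ be a prime. The $p$-torsion $\sha(A/\QQ)[p]$ of the Tate-Shafarevich group is finite, and one would like to know how large it can be. As $\sha$ is compatible with products, the dimension of $A$ should be kept fixed. Denote by $g(p)$ the least integer $g$ such that $\dim_{\FF_p}\sha(A/\QQ)[p]$ is unbounded as $A$ runs through the abelian varieties of dimension $g$ over $\QQ$.

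One expects that $g(p)=1$ for all $p$. This was proved for $p=3$ by Cassels \cite{Cas}, for $p=2$ by B\"olling \cite{Bol}, and for $p=5,7,13$ by Fisher \cite{Fis} and Matsuno \cite{Mat07}. However, it is not even known that infinitely many primes occur as orders of elements of $\sha$ for elliptic curves over $\QQ$. The finiteness of $g(p)$ for all $p$ is due to Kloosterman \cite{Klo}, whose bound is polynomial in $p$. A linear bound follows by Weil restriction from the work of Clark and Sharif \cite{CS}, or of Matsuno \cite{Mat09}, on elliptic curves over fields of degree $p$.

\begin{thm}[Clark--Sharif, Matsuno]\label{thm:known}
For every prime $p$ we have $g(p)\le p$.
\end{thm}

Flynn and Shnidman \cite{FS} obtained absolutely simple examples, isogenous to the Jacobians of the curves $y^p=x(x-1)(x-a)$ of genus $p-1$. All these constructions use a modular curve of level $p$, a field extension of degree $p$, or an automorphism of order $p$. Each of them costs a dimension at least proportional to $p$.

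\begin{que}
Is $g(p)=o(p)$? Is $g(p)$ even smaller than every fixed positive power of $p$, for $p$ large?
\end{que}

We answer both questions affirmatively.

\begin{thm}\label{thm:main}
There is an absolute constant $c$ such that $g(p)\le(\log p)^c$ for every odd prime $p$.
\end{thm}

The theorem is unconditional; in particular, we do not assume that Tate-Shafarevich groups are finite. We do not prove that $g(p)$ is bounded. Our examples are Weil restrictions, so they are not absolutely simple.

As in \cite{Cas}, \cite{Fis} and \cite{Klo}, the elements of $\sha$ come from an isogeny of degree $p$ whose Selmer group is enlarged by many primes of bad reduction. The main difficulty is to find such an isogeny in small dimension. Flynn \cite{Fly} and Lepr\'evost \cite{Lep} produced torsion points on hyperelliptic Jacobians from functions whose divisors are supported on a few points. The orders they obtain are linear or quadratic in the genus. We apply the same principle to non-hyperelliptic equations which carry many such functions, and we obtain the following result along the way.

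\begin{thm}\label{thm:torsion}
There is an absolute constant $c$ such that every odd prime $p$ is the order of a rational point on an abelian variety over $\QQ$ of dimension at most $(\log p)^c$.
\end{thm}

For comparison, if $A/\QQ$ has good reduction at $2$ and a rational point of odd order $p$, then $p\le(1+\sqrt2)^{2\dim A}$ by the Weil bound.

The paper is organised as follows. Section \ref{sec:control} gives a criterion for a family of Jacobians with an isogeny of degree $p$ to produce unbounded $p$-torsion in $\sha$. Most of the work there goes into bounding Mordell-Weil ranks at a small cost in dimension. In Section \ref{sec:construct} we attach families of curves to lattice polygons, choose the polygon according to $p$, verify the criterion, and deduce the two theorems.

\begin{Not}
For a number field $K$ we write $\Gal_K$ for its absolute Galois group and $K_v$ for its completion at a place $v$. If $v$ is finite, then $v$ also denotes the normalised valuation, $\cO_v$ is the valuation ring, $k_v$ the residue field, and $I_v$ the inertia group. The Tamagawa number of an abelian variety $A/K$ at $v$ is $c_v(A)$, and $T_\ell A$ is the $\ell$-adic Tate module. We write $\mub_p$ for the Galois module of $p$-th roots of unity and identify $H^1(K,\mub_p)$ with $K^*/K^{*p}$. Constants implied by an exponent $O(1)$ are absolute.
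\end{Not}

\section{Forcing $p$-torsion into Tate-Shafarevich groups in a family}\label{sec:control}

A large Selmer group yields a large Tate-Shafarevich group only if the rank is small. Matsuno \cite{Mat07} achieves this for elliptic curves by a quadratic twist which is trivial at the relevant bad primes. We twist by a character of odd prime order $\ell\ne p$, and bound the rank by an $\ell$-descent. Two problems arise. The bad primes which enlarge the Selmer group at $p$ must not enlarge the one at $\ell$. Also $\ell$ must be small, because the twist multiplies the dimension by $\ell$.

After recalling the duality theorems, we bound the rank in terms of Tamagawa numbers of isogenous varieties. We then find a small $\ell$ by a topological argument. The outcome is Theorem \ref{thm:criterion}.

\subsection{Selmer groups and Tamagawa numbers}

Let $\phi:A\to B$ be an isogeny over a number field $K$, and let $\phi_v$ be the induced map on $K_v$-points. The connecting homomorphism identifies $\coker\phi_v$ with a subgroup of $H^1(K_v,A[\phi])$, the \emph{Kummer image}. If $v$ is finite and $v\nmid\deg\phi$, then by \cite[Lemma 3.8]{Sch96} (see also \cite[Section 2.2]{Kei})
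\begin{equation}\label{equ:tamagawa}
z_v(\phi):=\frac{\#\coker\phi_v}{\#\ker\phi_v}=\frac{c_v(B)}{c_v(A)}.
\end{equation}
If moreover the reduction at $v$ is good, then the Kummer image is the unramified subgroup.

A \emph{Selmer structure} $\cF$ on a finite Galois module $W$ of odd order consists of subgroups $\cF_v\subseteq H^1(K_v,W)$, almost all equal to the unramified subgroup. It defines a Selmer group $\Sel_\cF(W)\subseteq H^1(K,W)$. The orthogonal complements $\cF_v^*$ form a Selmer structure on the Cartier dual $W^*$. For the following see \cite[Theorem 2.19]{DDT} and \cite[Theorem 2.3.4]{MR04}.

\begin{thm}[Poitou--Tate, Greenberg--Wiles]\label{thm:duality}
(i) We have
$$\frac{\#\Sel_\cF(W)}{\#\Sel_{\cF^*}(W^*)}=\frac{\#H^0(K,W)}{\#H^0(K,W^*)}\prod_v\frac{\#\cF_v}{\#H^0(K_v,W)}.$$

(ii) If $\cF_v\subseteq\cG_v$ for all $v$, then the images of
$$\Sel_\cG(W)\to\bigoplus_v\cG_v/\cF_v\quad\text{and}\quad\Sel_{\cF^*}(W^*)\to\bigoplus_v\cF_v^*/\cG_v^*$$
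are exact annihilators under the sum of the local Tate pairings.
\end{thm}

\subsection{Bounding the growth of the rank in a cyclic extension}\label{sec:rank}

Let $J/K$ be an abelian variety of dimension $g$ and let $\ell$ be an odd prime. Choose a composition series $0=M_0\subset\dots\subset M_t=J[\ell]$ of Galois modules, so $t\le2g$. Put $J_i:=J/M_i$ and let $\phi_i:J_{i-1}\to J_i$ be the isogeny with kernel $W_i:=M_i/M_{i-1}$. Let $\Sigma$ be a finite set of places containing the infinite places, the places above $\ell$, and the places of bad reduction.

\begin{pro}\label{pro:rank}
Suppose that $b\ge0$ and $\prod_{v\in\Sigma}z_v(\phi_i)\le\ell^b$ for all $i$. Then there is a cyclic extension $L/K$ of degree $\ell$, in which all places of $\Sigma$ split completely, such that $\rk J(L)-\rk J(K)$ is bounded in terms of $g$, $\ell$ and $b$ only.
\end{pro}

The point is that the bound does not involve $\#\Sigma$. The proof applies the method of Mazur and Rubin \cite{MR10}, \cite{MR18} to all the $W_i$ at once.

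Put $E:=K(J[\ell],\mub_\ell)$. For $\chi\in\Hom(\Gal_K,\FF_\ell)$ let $Q(\chi)$ be the set of primes at which $\chi$ ramifies. We call $\chi$ \emph{allowed} if it is locally trivial at $\Sigma$ and all primes of $Q(\chi)$ split completely in $E$. For such $\chi$, and for $W=W_i$ or $W=J[\ell]$, we define a Selmer structure on $W$ as follows. At $v\in\Sigma$ take the Kummer image of $\phi_i$, respectively of multiplication by $\ell$. At $v\in Q(\chi)$ take
$$\chi_v\otimes W\subset H^1(K_v,\FF_\ell)\otimes W=H^1(K_v,W),$$
which is a complement of the unramified subgroup and has order $\#W$. Elsewhere take the unramified subgroup. We write $\Sel_\chi(W)$ for the Selmer group, and $\Sel_\chi(W^*)$ for the Selmer group of the dual structure. Theorem \ref{thm:duality}(i) gives
\begin{equation}\label{equ:balance}
\dim\Sel_\chi(W_i)\le\dim\Sel_\chi(W_i^*)+b+2g.
\end{equation}

\begin{lem}\label{lem:descent}
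If $\chi\ne0$ is allowed and cuts out the field $L$, then
$$\rk J(L)-\rk J(K)\le(\ell-1)\sum_{i=1}^t\dim\Sel_\chi(W_i).$$
\end{lem}
\begin{proof}
Let $B$ be the kernel of the trace $\Res_{L/K}J\to J$. It is the twist of $J\otimes\ZZ[\zeta_\ell]$ by the character $\zeta_\ell^\chi$, and its rank is $\rk J(L)-\rk J(K)$. For $\pi:=\zeta_\ell-1$ we have $B[\pi]\cong J[\ell]$.

We claim that the Selmer group of $\pi$ is $\Sel_\chi(J[\ell])$. At $v\in\Sigma$ the twist is trivial, so the Kummer images of $\pi$ on $B$ and of $\ell$ on $J$ agree. Outside $\Sigma\cup Q(\chi)$ the variety $B$ has good reduction. At $v\in Q(\chi)$ inertia acts on $B[\ell^\infty]$ through $\zeta_\ell^\chi$, so $B(K_v)[\ell^\infty]=B[\pi]$. Hence the Kummer image consists of the cocycles $\sigma\mapsto(\sigma-1)P$ with $P\in B[\pi^2]$. As $\pi^2\mid\ell$ and $v$ splits in $E$, such a cocycle equals $\sigma\mapsto\chi(\sigma)\pi P$. This proves the claim, and therefore $\rk B(K)\le(\ell-1)\dim\Sel_\chi(J[\ell])$.

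At every place, the local condition on $W_i$ is obtained from the one on $J[\ell]$ by taking the preimage in $H^1(K_v,M_i)$ and then the image in $H^1(K_v,W_i)$. With the preimage conditions on the $M_i$, the sequences $\Sel(M_{i-1})\to\Sel(M_i)\to\Sel_\chi(W_i)$ are exact. The lemma follows by induction on $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:rank}]
Put $b_0:=16g^2+2g\ell^{4g^2+1}$ and $d(\chi):=\max_i\dim\Sel_\chi(W_i)$. We show that for each allowed $\chi$ there is an allowed $\tilde\chi\neq0$ with
\begin{equation}\label{equ:step}
d(\tilde\chi)\le\max\{d(\chi)-1,\ b_0+b+8g\}.
\end{equation}
The proposition follows by iterating this, starting from $\chi=0$, and applying Lemma \ref{lem:descent}.

Let $E'$ be the maximal abelian extension of $E$ of exponent $\ell$ which is unramified outside $\Sigma\cup Q(\chi)$, and put $G:=\Gal(E'/E)$. Let $W$ be one of the at most $4g$ modules $W_i$, $W_i^*$. Call it \emph{large} if $\dim\Sel_\chi(W)>b_0$. Restriction maps $\Sel_\chi(W)$ to the equivariant homomorphisms $G\to W$, and the kernel has dimension at most $2g[E:K]\le 2g\ell^{4g^2+1}$. So if $W$ is large, there are $8g$ Selmer classes whose restrictions are linearly independent over the field $\End_{\Gal_K}(W)$. As $W$ is simple, they define a surjection $G\to W^{8g}$.

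Choose $\sigma_1,\sigma_2\in G$ uniformly and independently. The values of these classes at $(\sigma_1,\sigma_2)$ are $8g$ independent uniform vectors in $W^2$. They fail to span $W^2$ with probability at most $\ell^{4g-8g}$. Since $4g\ell^{-4g}<1$, we can fix $\sigma_1,\sigma_2$ such that
\begin{equation}\label{equ:onto}
\Sel_\chi(W)\to W^2,\quad\xi\mapsto(\xi(\sigma_1),\xi(\sigma_2)),
\end{equation}
is surjective for all large $W$. Put $\sigma_3:=(\sigma_1\sigma_2)^{-1}$. Choose distinct primes $v_1,v_2,v_3\notin\Sigma\cup Q(\chi)$ of $K$, and primes of $E'$ above them with Frobenius elements $\sigma_1,\sigma_2,\sigma_3$.

Fix an isomorphism of groups $\iota:\mub_\ell\to\FF_\ell$. At each $v_j$ there is a ramified local character whose Tate pairing with an unramified class $\xi\in H^1(K_{v_j},\mub_\ell)$ is $\iota(\xi(\sigma_j))$. If $\xi\in H^1(K,\mub_\ell)$ is unramified outside $\Sigma\cup Q(\chi)$, then these three values add up to $0$. By Theorem \ref{thm:duality}(ii) there is thus a character $\chi'$ with $Q(\chi')=\{v_1,v_2,v_3\}$ which is locally trivial at $\Sigma\cup Q(\chi)$. Then $\tilde\chi:=\chi+\chi'$ is allowed and non-zero, and its local conditions differ from those of $\chi$ only at the $v_j$.

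Let $\rho$ and $\rho^*$ be the ranks of the localisation maps at $\{v_1,v_2,v_3\}$ on $\Sel_\chi(W_i)$ and on $\Sel_\chi(W_i^*)$. By Theorem \ref{thm:duality}(ii), removing the conditions at the $v_j$ raises the dimension of $\Sel_\chi(W_i)$ by $3\dim W_i-\rho^*$. Imposing the new conditions lowers it by at least $\rho$, as they are complementary to the unramified ones. Hence
$$\dim\Sel_{\tilde\chi}(W_i)\le\dim\Sel_\chi(W_i)+3\dim W_i-\rho-\rho^*.$$
If $\dim\Sel_\chi(W_i)>b_0+b+2g$, then $W_i$ and $W_i^*$ are both large by \eqref{equ:balance}. In this case $\rho,\rho^*\ge2\dim W_i$ by \eqref{equ:onto}, and the dimension drops. In the other case the new dimension is at most $b_0+b+8g$. This proves \eqref{equ:step}.
\end{proof}

\subsection{A small prime for the monodromy}

For the rest of this section we work in the following situation.

\begin{Set}\label{set:family}
Let $K$ be a number field and let $F\in K[x,s,u]$ have total degree at most $D$, where $D\ge2$. Assume that $F=0$ defines a geometrically integral curve over $K(u)$ of geometric genus $g\ge1$. Note that $g\le D^2$. Over a dense open subset $U$ of the $u$-line, the smooth projective models $C_u$ of the fibres form a smooth family, and their Jacobians $J_u$ form an abelian scheme $J\to U$. We denote by $\Gamma_\ell$ the image of the geometric fundamental group of $U$ in $\operatorname{Aut}(T_\ell J)$.
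\end{Set}

Bounding traces in order to control a monodromy representation is an idea of Deligne \cite{Del87}. We need a bound in terms of $D$ alone, and we get it from braids.

\begin{lem}[Existence of a small auxiliary prime]\label{lem:small-prime}
In Setting \ref{set:family} there is an odd prime $\ell\le D^{O(1)}$ such that all $\Gamma_\ell$-stable lattices in $T_\ell J\otimes\QQ_\ell$ are isomorphic as $\Gamma_\ell$-modules.
\end{lem}
\begin{proof}
We work over $\CC$. Consider the product of the leading coefficient and the discriminant of $F$ with respect to $x$. Let $\beta(s,u)$ be the product of its distinct irreducible factors which involve $s$; it has degree $D^{O(1)}$. Shrinking $U$ does not change the monodromy group. So we may assume that for $u\in U$ the roots $s_1(u),\dots,s_d(u)$ of $\beta$ are distinct and constant in number, and that $\{F=0,\ \beta\ne0\}$ is a finite covering space of $\{(s,u):u\in U,\ \beta\ne0\}$. For a general base point $u_0$, the group $\pi_1(U(\CC),u_0)$ is generated by the boundaries of thin triangles with a vertex at $u_0$, one around each puncture.

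We first bound the length of the braid which the $s_i$ describe along a side $u=u_1+\tau(u_2-u_1)$, $\tau\in[0,1]$, of such a triangle. After a rotation of the $s$-plane, the product
$$\prod_{i\ne j}\ \prod_{k\ne l}\bigl((s_i-s_j)+\overline{(s_k-s_l)}\bigr)$$
is non-zero at all vertices of all the triangles. It is symmetric in the $s_i$, and separately in the $\overline{s_k}$. Hence along a side it is a non-zero rational function of $\tau$ of degree $D^{O(1)}$. So there are only $D^{O(1)}$ values of $\tau$ at which two of the $s_i$ have the same real part. Near such a value, points with the same real part keep distinct imaginary parts, so up to isotopy any two strands cross at most once there. Thus each triangle gives a braid of length $D^{O(1)}$ in the standard generators.

A standard generator of the braid group, or its inverse, sends each free generator of the fundamental group of the punctured plane to a word of length at most $3$. So a braid of length $\lambda$ is represented by a self-map of a wedge of circles which sends each edge to a path of length at most $3^\lambda$. The same holds for its lifts to a finite cover. Hence its eigenvalues on the cellular chains of the cover, and therefore on the subquotient $H:=H_1(C_{u_0}(\CC),\ZZ)$, have absolute value at most $3^\lambda$.

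Let $R\subseteq\End(H)$ be the ring generated by the monodromy group. The algebra $R\otimes\QQ$ has dimension at most $4g^2$, so it has a basis $\gamma_1,\gamma_2,\dots$ consisting of words of length at most $4g^2$ in our generators. It is semisimple by \cite[Th\'eor\`eme 4.2.6]{Del71}. So $\det(\tr(\gamma_i\gamma_j\mid H))$ is a non-zero integer, and by the above its absolute value is at most $\exp(D^{O(1)})$. By Chebyshev's estimate there is an odd prime $\ell\le D^{O(1)}$ not dividing it.

The $\ZZ_\ell$-span of the $\gamma_i$ is then self-dual for the trace form. As this form is integral on every order, no order of $R\otimes\QQ_\ell$ contains that span properly. Thus $R\otimes\ZZ_\ell$, which is the $\ZZ_\ell$-span of $\Gamma_\ell$, is a maximal order. Over a maximal order in a semisimple $\QQ_\ell$-algebra, two lattices spanning the same module are isomorphic \cite[Theorem 18.10]{Rei}.
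\end{proof}

\subsection{A criterion for unbounded $p$-torsion}

We specialise at $u=1/n$ for positive integers $n$. The next lemma allows us to prescribe many prime factors of $n$ while keeping the hypothesis of Proposition \ref{pro:rank}. The remaining bad primes are limited by a sieve, as in \cite{Klo}.

\begin{lem}\label{lem:specialise}
Assume Setting \ref{set:family}, let $\ell$ be as in Lemma \ref{lem:small-prime}, and let $p>\max\{\ell,2g+1\}$ be a prime. Let $\Sigma_1$ be a finite set of places of $K$. There is a constant $b_1$ such that for every $r$ there are infinitely many positive integers $n$, each with disjoint finite sets $S$ and $\Sigma_0$ of places of $K$, satisfying the following.

(i) We have $\#\Sigma_0\le b_1$, and $\Sigma_0$ contains $\Sigma_1$, the infinite places, and the places above $\ell p$. The Jacobian $J_{1/n}$ has good reduction outside $S\cup\Sigma_0$.

(ii) We have $\#S\ge r$, and $p\nmid v(n)$ for all $v\in S$.

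(iii) For the isogenies $\phi_i$ attached to $J_{1/n}$ in Section \ref{sec:rank} we have $z_v(\phi_i)=1$ for all $v\in S$.
\end{lem}
\begin{proof}
We first fix three objects which do not depend on $r$. Write $w:=1/u$.

By spreading out $J\to U$ we find a non-zero $\Lambda\in\ZZ[w]$ such that, whenever $\Lambda(n)\ne0$, we have $1/n\in U$ and $J_{1/n}$ has good reduction at all primes not dividing $\Lambda(n)$.

Let $K_\infty$ be the constant field of $K(w)(J[\ell^\infty])$. It lies in $K(J_{u_0}[\ell^\infty])$ for any $u_0\in U(K)$, so only finitely many primes ramify in it. If $v$ is unramified in $K_\infty$, then for every $u\in U(K)$ the group $I_v$ acts on $T_\ell J_u$ through $\Gamma_\ell$.

Let $k$ be the ramification index of $K(w)(J[\ell])/K(w)$ at $w=0$. The local monodromy is a quasi-unipotent integer matrix of size $2g$. So the prime factors of $k$ are at most $\max\{\ell,2g+1\}$, and $p\nmid k$. Choose a primitive element of this extension which is integral over $K[w]$. By Eisenstein's theorem its conjugates lie in $\cO_{K_1}[1/N_1][[w^{1/k}]]$ for some number field $K_1\supseteq K$ and some integer $N_1\ge1$.

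Now choose $r$ rational primes $q\nmid k\ell pN_1$ which split completely in $K_1$, are unramified in $K_\infty$, and do not lie below $\Sigma_1$. Let $S$ be the set of primes of $K$ above them. Consider the arithmetic progression
$$n\equiv q^k\pmod{q^{k+1}}\quad\text{for all chosen }q.$$
Its members satisfy (ii). By the fundamental lemma of sieve theory \cite[Theorem 2.5]{HR} there are constants $b_2,b_3$, depending only on $\Lambda$, with the following property. As $X\to\infty$, the progression contains $\gg X/(\log X)^{\deg\Lambda}$ positive integers $n\le X$ for which $\Lambda(n)$ has no prime factor in $[b_2,X^{1/b_3}]$ apart from the chosen ones. For such $n$ and large $X$, the number of other prime factors of $\Lambda(n)$ is at most $b_2+2b_3\deg\Lambda$. This gives (i). By Hilbert's irreducibility theorem \cite[Section 9.7]{Ser}, for all but $O(X^{1/2}\log X)$ of the integers $n\le X$, the image of $\Gal_K$ on $J_{1/n}[\ell]$ is the full image of $\Gal_{K(w)}$. We keep only those $n$.

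It remains to prove (iii). Let $v\in S$ lie above $q$. Then $n$ is the $k$-th power of an element of $q\ZZ_q$, at which the above series converge. So, apart from finitely many $n$, all points of $J_{1/n}[\ell]$ are defined over $K_v$. As $\ell\ge3$, Raynaud's criterion \cite[Expos\'e IX, 4.7]{SGA} shows that the reduction at $v$ is semistable. Frobenius acts on the character group of the toric part with finite order and trivially modulo $\ell$, so the torus is split. The same is then true for the quotients $J_i$ of $J_{1/n}$, and so their component groups are constant. By \cite[Expos\'e IX, \S11]{SGA}, the $\ell$-part of $c_v(J_i)$ is therefore the order of the torsion subgroup of $H^1(I_v,T_\ell J_i)$.

By the choice of $n$ the modules $M_i$ are $\Gamma_\ell$-stable, and hence so are the lattices $T_\ell J_i$. By Lemma \ref{lem:small-prime} these lattices are isomorphic as $\Gamma_\ell$-modules, and thus as $I_v$-modules. So the $\ell$-part of $c_v(J_i)$ does not depend on $i$. As $z_v(\phi_i)$ is a power of $\ell$, (iii) follows from \eqref{equ:tamagawa}.
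\end{proof}

\begin{thm}[Criterion for unbounded $p$-torsion]\label{thm:criterion}
Assume Setting \ref{set:family}, let $\ell$ be as in Lemma \ref{lem:small-prime}, and let $p>\max\{\ell,2g+1\}$ be a prime. Let $\Sigma_1$ be a finite set of places, and let $S(n)$ be the set of finite places $v\notin\Sigma_1$ with $p\nmid v(n)$. Suppose that for all but finitely many $n\ge1$ with $S(n)\ne\emptyset$ there is an isogeny $\psi:A\to J_{1/n}$ over $K$ with kernel $\mub_p$, whose Kummer image is all of $K_v^*/K_v^{*p}$ for every $v\in S(n)$. Then
$$g(p)\le g\cdot\ell\cdot[K:\QQ].$$
\end{thm}
\begin{proof}
In this proof, \emph{bounded} means bounded independently of $r$. Given $r\ge1$, choose a large $n$ together with $S$ and $\Sigma_0$ as in Lemma \ref{lem:specialise}, so that $S\subseteq S(n)$. For $v\in\Sigma_0$ the number $z_v(\phi_i)\le\#H^1(K_v,W_i)$ is bounded by the local Euler characteristic formula. So Proposition \ref{pro:rank} applies to $J_{1/n}$ and $\Sigma=S\cup\Sigma_0$ with bounded $b$. We get a cyclic extension $L/K$ of degree $\ell$, split at $\Sigma$, for which $\rk J_{1/n}(L)-\rk J_{1/n}(K)$ is bounded.

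Apply the idempotent $\varepsilon:=1-\frac1\ell\sum_{\sigma\in\Gal(L/K)}\sigma$ to the exact sequence
$$0\to J_{1/n}(L)/\psi A(L)\to\Sel^\psi(A/L)\to\sha(A/L)[\psi]\to0.$$
The group on the left is a quotient of $J_{1/n}(L)/p$. Its $\varepsilon$-part therefore has dimension at most $\rk J_{1/n}(L)-\rk J_{1/n}(K)+2g$, which is bounded.

Let $\mathcal U\subset L^*/L^{*p}$ be the image of the group of $S$-units of $L$. As $S$ splits completely in $L$, we have $\dim\varepsilon\mathcal U\ge(\ell-1)r$. The elements of $\varepsilon\mathcal U$ which are $p$-th powers at all places above $\Sigma_0$ form a subspace of bounded codimension. This subspace lies in $\Sel^\psi(A/L)$. Indeed, above $S$ the Kummer image is everything, and outside $\Sigma$ it consists of the classes of units.

Hence $\dim\sha(A/L)[p]$ tends to infinity with $r$. By Shapiro's lemma, $\sha(A/L)$ is the Tate-Shafarevich group of $\Res_{L/\QQ}A_L$, which has dimension $g\ell[K:\QQ]$ for every $r$.
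\end{proof}

\section{Constructing Jacobians of small dimension with a point of order $p$ from lattice polygons}\label{sec:construct}

In the first subsection we attach a pencil of curves and a rational number $\Theta$ to a convex lattice polygon. In the second we show that, if $p$ divides the numerator of $\Theta$, then the curves carry a function whose divisor is divisible by $p$. The third subsection computes the Kummer images of the resulting isogeny. The number $\Theta$ is a sum of many fractions, so its numerator can be far larger than the genus. In the fourth subsection we use this to choose a small polygon for each $p$.

\subsection{Curves attached to polygons}

We write $\det((X,Y),(X',Y')):=XY'-YX'$. By the \emph{steepness} of a vector $(a,-b)$ with $a>0$ we mean $b/a$.

\begin{Set}\label{set:polygon}
A \emph{polygon} is a sequence of points $V_k=(X_k,Y_k)\in\ZZ^2$, $-1\le k\le m$, with $m\ge1$, of the following kind. We have $V_{-1}=(1,e)$ with $e\ge1$. The edges $V_k-V_{k-1}=(a_k,-b_k)$, $0\le k\le m$, have $a_k>0$, and their steepnesses $j_k:=b_k/a_k$ satisfy
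$$j_0=0,\qquad 1<j_1<j_2<\dots<j_m.$$
Finally, $M:=\sum a_k$ is larger than $N:=\sum b_k$. Note that $V_m=(M+1,e-N)$. The integers
$$D_k:=\det(V_k,V_{k-1})=a_kG_k,\qquad G_k:=e+j_k+\sum_{l<k}(a_lj_k-b_l),$$
are positive. We put
\begin{equation}\label{equ:theta}
\Theta:=\frac1N-\frac1{(M+1)(Me+N)}+\sum_{k=0}^m\frac{(X_k-X_{k-1})^2}{X_{k-1}X_kD_k}.
\end{equation}
We call the polygon \emph{adapted} to a prime $p$ if $p$ is larger than $Me+N$ and all the $D_k$, and $\Theta\equiv0\pmod p$.

Let $K:=\QQ(\mub_N)$. Choose a factorisation
$$1-s^N=\prod_{k=0}^mP_k(s),\qquad P_k=\sum_iP_{k,i}s^i\in\cO_K[s],$$
with $\deg P_k=b_k$ and $P_k(0)=1$. Put
$$f_k:=\sum_{i=0}^{b_k}P_{k,i}\,s^ix^{\max(a_k-i,\,0)},\qquad\Pi:=\prod_{k=0}^mf_k,\qquad y:=1-x.$$
So $f_0=x^{a_0}$ and $f_k(1,s)=P_k(s)$. The curves we study are given by
\begin{equation}\label{equ:curve}
F:=(1-us^ey)\,\Pi+s^N=0.
\end{equation}
\end{Set}

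We have $\Pi=1-s^N+y\Pi_1$, where $\Pi_1\in\cO_K[x,s]$ has degree at most $N$ in $s$. This gives a second form of the equation:
\begin{equation}\label{equ:curve2}
F=1-y\,(us^e\Pi-\Pi_1).
\end{equation}
By \eqref{equ:curve} the $f_k$ have no zeros on the curve away from $s=0,\infty$, and by \eqref{equ:curve2} neither has $y$.

\begin{lem}\label{lem:irreducible}
The curve $F=0$ is geometrically integral over $K(u)$, and $F$ has total degree at most $M+N+e+2$.
\end{lem}
\begin{proof}
The polynomial $F$ is linear in $u$, with coprime coefficients $\Pi+s^N$ and $-s^ey\Pi$. So it is irreducible over $K(u)$. Substituting $y=z/(us^e)$ turns $(us^e)^MF$ into a polynomial in $z$ and $s$ with
\begin{equation}\label{equ:branch}
(us^e)^MF\equiv(1-z)(-z)^M\pmod s.
\end{equation}
The simple root $z=1$ lifts to $K(u)[[s]]$. Hence the function field has a place of degree one over $K(u)$, and the curve is geometrically integral. The degree bound is clear.
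\end{proof}

As before, $C_u$ denotes the smooth projective model of the fibre at $u$, and $J_u$ its Jacobian. From now on $u\in K^*$ avoids the finitely many values at which the fibre is not geometrically integral.

\subsection{A function with divisor divisible by $p$}

\begin{lem}[Zeros and poles]\label{lem:places}
The functions $s,y,f_0,\dots,f_m$ on $C_u$ have zeros and poles only above $s=0$ and $s=\infty$. Let $\nu$ be the valuation at such a point, normalised by $\nu(s)=\pm1$. Then $\nu$ is given by one of the rows below, where $0\le k\le m$.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c||c|c|c|}
\hline
type & $\nu(s)$ & $\nu(y)$ & $\nu(f_l)$\\
\hline
\textnormal{I} & $1$ & $0$ & $a_lN/M$\\
\textnormal{II} & $1$ & $-e$ & $-a_le$\\
\textnormal{III} & $-1$ & $e+N$ & $-b_l$\\
$\textnormal{IV}_k$ & $-1$ & $-j_k$ & $-a_lj_k\ (l<k),\quad G_k-b_k\ (l=k),\quad -b_l\ (l>k)$\\
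\hline
\end{tabular}
\end{center}
\end{lem}
\begin{proof}
The leading coefficient of $F$ in $x$ is $us^e$, so $x$ has no poles away from $s=0,\infty$. With \eqref{equ:curve} and \eqref{equ:curve2} this proves the first statement. Put $f:=1-us^ey$, so that
\begin{equation}\label{equ:sum}
\nu(f)+\sum_l\nu(f_l)=N\nu(s).
\end{equation}

Suppose $\nu(s)=1$. If $\nu(x)\ge1$, then $\nu(f)=0$ and $\nu(f_l)\ge a_l$, which contradicts \eqref{equ:sum} as $M>N$. So $\nu(x)<1$, and hence $\nu(f_l)=a_l\nu(x)$. If $\nu(x)\ge0$, then $\nu(f)=0$ and $\nu(x)=N/M$, which is type I. If $\nu(x)<0$, then $\nu(f)>0$ by \eqref{equ:sum}. This forces $\nu(x)=\nu(y)=-e$, which is type II.

Suppose $\nu(s)=-1$, and put $\xi:=-\nu(y)$. We claim that
$$-\nu(f_l)=\max(a_l\xi,b_l)\quad\text{if }\xi\ne j_l.$$
For $l=0$ this is clear. For $l\ge1$ we have $b_l>a_l$, so each monomial of $f_l$ other than $x^{a_l}$ and $s^{b_l}$ has a pole of order less than $\max(a_l\xi,b_l)$. This gives the claim. If $\xi<0$, then $\nu(x)=0$, $\nu(\Pi)=-N$ and $\nu(\Pi_1)\ge-N$. So \eqref{equ:curve2} gives $\nu(y)=e+N$, which is type III. If $\xi\ge0$, then $-\nu(f)=e+\xi>0$. As $\sum_l\max(a_l\xi,b_l)\ge N$, equation \eqref{equ:sum} forces $\xi=j_k$ for some $k$. It then determines $\nu(f_k)$, and we get type $\mathrm{IV}_k$.
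\end{proof}

\begin{pro}\label{pro:function}
Assume that the polygon is adapted to $p$. Then there are integers $\sigma,\gamma,c_0,\dots,c_m$, independent of $u$, such that the divisor of
$$h:=s^\sigma y^\gamma\prod_{k=0}^mf_k^{c_k}$$
on $C_u$ is divisible by $p$. With $\kappa:=\sum c_ka_k$ they satisfy
\begin{equation}\label{equ:exponents}
\sigma-e\gamma\equiv e\kappa\not\equiv0\pmod p.
\end{equation}
\end{pro}
\begin{proof}
All denominators below and in Lemma \ref{lem:places} are prime to $p$. So we can compute in $\FF_p$ and lift the exponents to $\ZZ$ at the end. Define
$$t_{-1}:=\frac1N,\qquad t_k:=t_{k-1}+\frac{(X_k-X_{k-1})^2}{X_{k-1}X_kD_k},\qquad U_k:=t_kV_k+(0,1/X_k).$$
Then $\det(V_k,U_k)=1$ for all $k$, and
$$\det(V_k-V_{k-1},\,U_k-U_{k-1})=2-\frac{X_k}{X_{k-1}}-\frac{X_{k-1}}{X_k}+(t_k-t_{k-1})D_k=0.$$
Hence there is $c_k\in\FF_p$ with $U_k-U_{k-1}=c_k(V_k-V_{k-1})$.

The hypothesis $\Theta=0$ in $\FF_p$ says that $t_m=1/((M+1)(Me+N))$. So the two end points are
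$$U_{-1}=\frac{(1,\,e+N)}N,\qquad U_m=\frac{(1,\,e)}{Me+N}.$$
Put $\gamma:=1/N$ and $\sigma:=e/(Me+N)$. Comparing coordinates in $U_m-U_{-1}=\sum c_l(a_l,-b_l)$ gives
\begin{equation}\label{equ:ends}
e(\gamma+\kappa)=\sigma,\qquad\kappa=-\frac MN\,\sigma,\qquad\sum_lc_lb_l=(e+N)\gamma-\sigma.
\end{equation}
The first two equalities imply \eqref{equ:exponents}. The three equalities also say that $\nu(h)=0$ in $\FF_p$ at the points of types II, I and III, respectively.

It remains to treat type $\mathrm{IV}_k$. Here
$$-\nu(h)=\Bigl(\sigma+\sum_{l\ge k}c_lb_l\Bigr)+j_k\Bigl(\gamma+\sum_{l<k}c_la_l\Bigr)-c_kG_k.$$
By \eqref{equ:ends}, the two brackets are the second and the first coordinate of $U_{k-1}$. Also $G_k=Y_{k-1}+j_kX_{k-1}$. Therefore
$$-a_k\nu(h)=\det(V_k-V_{k-1},\,U_{k-1}-c_kV_{k-1}).$$
Since $U_{k-1}-c_kV_{k-1}=U_k-c_kV_k$, the right hand side equals $\det(V_k,U_k)-\det(V_{k-1},U_{k-1})=0$.
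\end{proof}

\subsection{The Kummer images}

\begin{pro}\label{pro:kummer}
Assume that the polygon is adapted to $p$. There is a finite set $\Sigma_1$ of places of $K$, independent of $u$, with the following property. Suppose that $v\notin\Sigma_1$ is a finite place with $v(u)<0$ and $p\nmid v(u)$. Then the class $\tau$ of $\frac1p\dv(h)$ has order $p$ in $J_u(K)$. The dual $\psi:A\to J_u$ of the isogeny $J_u\to J_u/\langle\tau\rangle$ has kernel $\mub_p$, and its Kummer image at $v$ is $K_v^*/K_v^{*p}$.
\end{pro}
\begin{proof}
We show that the quotients $h(P)/h(P')$, for $P,P'\in C_u(K_v)$ away from $s=0,\infty$, generate $K_v^*/K_v^{*p}$. Then $h$ is not a constant multiple of a $p$-th power in $K(C_u)$, so $\tau\ne0$. The kernel of $\psi$ is the Cartier dual of $\langle\tau\rangle$. Up to sign, the connecting homomorphism of $\psi$ sends the class of $P-P'$ to $h(P)/h(P')$, see \cite[Section 2]{Sch98}. So the proposition will follow. We may assume that $v\nmid pN$ and that $k_v$ is large.

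First let $s\in\cO_v^*$ with $1-s^N\in\cO_v^*$, and substitute $y=z/u$. By \eqref{equ:curve2}, the polynomial $F$ reduces to $1-s^e(1-s^N)z$. Hensel's lemma gives a smooth $K_v$-point $P(s)$. At this point $x$ reduces to $1$, so $f_k$ reduces to $P_k(s)$. Up to a $1$-unit, which is a $p$-th power, we get
$$h(P(s))=u^{-\gamma}R(s),\qquad R(s):=s^{\sigma-e\gamma}\prod_kP_k(s)^{c_k-\gamma}.$$
By \eqref{equ:exponents} the order of $R$ at $s=0$ is prime to $p$. So for every $a\in k_v^*$ the curve $R(s)=at^p$ over $k_v$ is geometrically irreducible, of genus bounded independently of $v$. By the Weil bound, $R(s)$ represents every class of $k_v^*/k_v^{*p}$ once $k_v$ is large. Thus the quotients $h(P(s))/h(P(s'))$ represent the classes of all units.

Next let $s\in K_v^*$ be very close to $0$. The simple root $z=1$ in \eqref{equ:branch} gives a smooth $K_v$-point $P'$ with $v(y)=-v(us^e)$ and $v(f_k)=a_kv(y)$. By \eqref{equ:exponents},
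$$v(h(P'))=\sigma v(s)-(\gamma+\kappa)\,v(us^e)\equiv-(\gamma+\kappa)\,v(u)\pmod p.$$
At the points of the first kind, $h$ has valuation $-\gamma v(u)$. The difference $\kappa v(u)$ is prime to $p$, which finishes the proof.
\end{proof}

\begin{Exa}[$p=79$]
Take the polygon $(1,1),(3,1),(4,-1)$. Then $e=1$, $M=3$, $N=2$, $K=\QQ$, $D_0=2$, $D_1=7$, and
$$\Theta=\frac12-\frac1{20}+\frac23+\frac1{84}=\frac{79}{70}.$$
The curves are
$$\bigl(1-us(1-x)\bigr)\,x^2(x-s^2)+s^2=0.$$
Their Newton polygon has five interior lattice points, so their genus is at most $5$. There is one point of each of the types I, II, III, $\mathrm{IV}_0$, $\mathrm{IV}_1$. The orders of $s$, $y$, $x$, $x-s^2$ at these points are the rows of
$$\begin{pmatrix}3&1&-1&-2&-1\\0&-1&3&0&-2\\2&-1&0&1&-2\\2&-1&-2&-4&5\end{pmatrix},$$
whose maximal minors are $\pm79$, in agreement with Proposition \ref{pro:function}. By Proposition \ref{pro:kummer}, $J_{1/q}(\QQ)$ contains a point of order $79$ for every large prime $q$.
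\end{Exa}

\subsection{Choosing the polygon}

Adding a vertex to a polygon changes $\Theta$ by a small fraction. We arrange that these changes are a common factor times prescribed reciprocals $1/q$. We then use that sums of reciprocals of polylogarithmic size cover all residues modulo $p$; compare Croot \cite{Cro}. Here repetitions are allowed, so this follows from the Chinese remainder theorem.

\begin{lem}[Adding a vertex]\label{lem:vertex}
Let $R,\Delta\in\ZZ^2$ and $Z\ge2$. Suppose that $V^-=(Z-1)R-\Delta$ and $V^+=(Z-1)R+\Delta$ are consecutive vertices of a polygon, and that inserting $V=ZR$ between them gives a polygon again. Then the insertion increases $\Theta$ by
$$\frac2{Z^2(Z-1)\det(\Delta,R)}.$$
\end{lem}
\begin{proof}
The numbers $e$, $M$, $N$ do not change. Put $a:=(Z-1)/Z$ and $d:=Z\det(\Delta,R)$. Then $\det(V,V^-)=\det(V^+,V)=d$ and $\det(V^+,V^-)=2ad$. The first coordinates of $V^-,V,V^+$ are in the ratio $a-\eta:1:a+\eta$ for some $\eta$. So the sum in \eqref{equ:theta} changes by
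$$\frac1d\Bigl(2a+\frac{2a}{a^2-\eta^2}-4\Bigr)-\frac{4\eta^2}{2ad\,(a^2-\eta^2)}=\frac1d\Bigl(2a-4+\frac2a\Bigr)=\frac{2(1-a)^2}{ad},$$
which is the stated value.
\end{proof}

\begin{pro}\label{pro:polygon}
For every sufficiently large prime $p$ there is a polygon adapted to $p$ with $M,N=O((\log p)^{36})$ and $e=O((\log p)^{40})$.
\end{pro}
\begin{proof}
Put $\lambda:=\lceil2\log p\rceil$, $B:=\lambda^2$, $H:=2B^2$ and $Z:=H^8$. Let $q_1,\dots,q_B$ be a list containing each of $1,\dots,\lambda$ exactly $\lambda$ times. For $1\le i\le B$ define
$$R_i:=(H+i,\ H^2+1-i^2),\qquad T_i:=(1,-2i),\qquad S_i:=(1,\ H-i).$$
The $R_i$ lie on a parabola with tangent vectors $T_i$, and
$$\det(T_i,R_i)=(H+i)^2+1,\qquad\det(S_i,R_i)=1.$$
Write $H^6q_i=\alpha_i((H+i)^2+1)+\beta_i$ with integers $\alpha_i$ and $0\le\beta_i\le(H+i)^2$. For large $p$ we have $H^4/5\le\alpha_i\le H^5$. The vector $\Delta_i:=\alpha_iT_i+\beta_iS_i$ satisfies
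$$\det(\Delta_i,R_i)=H^6q_i,\qquad\Delta_i=\alpha_iT_i+O(H^3)=O(H^6).$$
Put $V_i^\pm:=(Z-1)R_i\pm\Delta_i$ and let $e$ be the second coordinate of $V_1^-$. For a subset $I\subseteq\{1,\dots,B\}$ consider the sequence
$$(1,e),\ V_1^-,\ V_1^+,\ V_2^-,\ V_2^+,\ \dots,\ V_B^-,\ V_B^+,$$
with $ZR_i$ inserted between $V_i^-$ and $V_i^+$ for each $i\in I$.

We check that this is a polygon when $p$ is large. The first edge is horizontal. Between $V_i^-$ and $V_i^+$ we have either the edge $2\Delta_i$ or the two edges $\Delta_i+R_i$ and $\Delta_i-R_i$. All three have positive first coordinate and steepness $2i+O(1/H)$. The edge $\Delta_i-R_i$ is steeper than $\Delta_i+R_i$, because $\det(\Delta_i,R_i)>0$. The edge from $V_i^+$ to $V_{i+1}^-$ is $(Z-1)(1,-2i-1)+O(H^6)$, of steepness $2i+1+O(1/H)$. So the steepnesses increase strictly, and all but the first exceed $1$. Finally,
$$M\sim ZH=H^9,\qquad N\sim ZB^2=H^9/2,\qquad e\sim ZH^2=H^{10}.$$
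Hence $M>N$ and the stated bounds hold. They also show that $Me+N$ and all the $D_k$ are smaller than $p$.

Denote the invariant of this polygon by $\Theta_I$. By Lemma \ref{lem:vertex},
$$\Theta_I=\Theta_\emptyset+\frac2{Z^2(Z-1)H^6}\sum_{i\in I}\frac1{q_i}.$$
It remains to see that $\sum_{i\in I}1/q_i$ takes every value modulo $p$. Let $Q$ be the product of the primes $q\le\lambda$. By the prime number theorem $Q>p$. For $0\le n<Q$ the Chinese remainder theorem gives integers $0\le r_q<q$ and $z$ with $n/Q=\sum_qr_q/q-z$. Necessarily $0\le z\le\lambda$. Hence
$$\frac nQ+\lambda=\sum_qr_q\cdot\frac1q+(\lambda-z)\cdot\frac11$$
is of the form $\sum_{i\in I}1/q_i$. As $n$ varies, the left hand side runs through all residues modulo $p$.
\end{proof}

\subsection{Proofs of the main theorems}

For both theorems it suffices to treat large $p$, since $\log3>1$ and we may increase $c$. For Theorem \ref{thm:main} this uses that $g(p)$ is finite by Theorem \ref{thm:known}. For Theorem \ref{thm:torsion} one can take the Weil restriction of an elliptic curve from its $p$-division field.

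So let $p$ be large, take the polygon from Proposition \ref{pro:polygon}, and let $K$ and $F$ be as in Setting \ref{set:polygon}. Then $[K:\QQ]\le N$, and by Lemma \ref{lem:irreducible} the degree $D$ of $F$ is at most $(\log p)^{O(1)}$. So the genus $g$ is at most $(\log p)^{O(1)}$ as well.

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Let $q$ be a large prime. By Proposition \ref{pro:kummer} the group $J_{1/q}(K)$ contains a point of order $p$. It is the group of rational points of $\Res_{K/\QQ}J_{1/q}$, which has dimension $g[K:\QQ]\le(\log p)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The preceding proof shows that $g\ge1$, so we are in Setting \ref{set:family}. The prime $\ell$ from Lemma \ref{lem:small-prime} is at most $(\log p)^{O(1)}$. In particular $p>\max\{\ell,2g+1\}$ for large $p$. Proposition \ref{pro:kummer}, with $u=1/n$, provides the isogenies required in Theorem \ref{thm:criterion}. We conclude that
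$$g(p)\le g\cdot\ell\cdot[K:\QQ]\le(\log p)^{O(1)}.\qedhere$$
\end{proof}

\begin{Rem}
We have made no attempt to optimise the exponents. As $F$ has degree $M+1$ in $x$ and $e+N$ in $s$, we have $g\le M(e+N)$. So the dimension in Theorem \ref{thm:torsion} is $O((\log p)^{112})$. In Theorem \ref{thm:main} it is multiplied by the prime $\ell$ from Lemma \ref{lem:small-prime}.
\end{Rem}

\end{document}
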